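\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\sumstar}{\mathop{\sideset{}{^*}\sum}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bnb}{\bar{\mathbf{n}}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,\mathrm{d}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Second moment of twisted Rankin--Selberg $L$-functions]{Second moment of twisted Rankin--Selberg $L$-functions\\ to arbitrary moduli}
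\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a power saving over the large sieve for the second moment of $\mathrm{GL}_2\times\mathrm{GL}_2$ Rankin--Selberg $L$-functions twisted by the Dirichlet characters to a single modulus, which may be prime. The proof needs neither a factorization of the modulus nor an Euler product, and it also covers forms of half-integral weight. It rests on one Hecke amplifier that detects all Eisenstein series at once.
\end{abstract}

\subjclass[2020]{Primary 11F66, 11M41; Secondary 11F37, 11F70}
\keywords{$L$-functions, moments, Rankin--Selberg convolution, amplification, Eisenstein series, arithmetic progressions}

\maketitle

\section{Introduction}
Moments measure how often the members of a family of $L$-functions can be large. For a fixed $L$-function $L(s,\pi)$ of degree $d\geqslant 2$, the approximate functional equation and the large sieve give
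\begin{equation}
\label{largesieve}
\sumstar_{\chi\Mod q}\int_{-T}^{T}\big|L\big(\tfrac12+it,\pi\otimes\chi\big)\big|^2\dx t\ll_{\pi,\eps}(qT)^{d/2+\eps},
\end{equation}
where the sum is over primitive characters. The Lindel\"of hypothesis predicts the exponent $1$. For $d\geqslant 3$, any power saving in \eqref{largesieve} implies a subconvex bound for every twist, and it also limits the number of twists of moderate size. The model result is the twelfth moment bound of Heath-Brown~\cite{HB}, which lowers the exponent for $\zeta(s)^6$ from $3$ to $2$. Its $q$-aspect analogue is due to Nunes~\cite{Nunes} for smooth square-free moduli and to Mili\'cevi\'c and White~\cite{MW} for powers of a fixed odd prime. Further savings were recently found by de Faveri and Pandey~\cite{dFP} for $\zeta(s)$ and by Miao and Zhang~\cite{MZ} for prime powers.

These theorems exploit two factorizations. The $L$-function splits into factors of degree one, and the family splits into short intervals or cosets. If only the first is available, the fourth moment of Dirichlet $L$-functions and the Weyl bound of Petrow and Young~\cite{PY} still give, for every $q$,
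\begin{equation}
\label{eighth}
\sumstar_{\chi\Mod q}\big|L\big(\tfrac12,\chi\big)^4\big|^2\ll_\eps q^{5/3+\eps}.
\end{equation}
If only the second is available, Pal~\cite{Pal} and Dasgupta, Leung and Young~\cite{DLY} have improved \eqref{largesieve} in the $t$-aspect for cusp forms on $\mathrm{GL}_3$. Our aim is to do without either factorization, in degree four. Let $\theta=\frac7{64}$ be the Kim--Sarnak~\cite{KS} exponent towards the Ramanujan--Selberg conjecture, and put
\[
\delta:=\frac{1-2\theta}{3}=\frac{25}{96}.
\]

\begin{thm}
\label{main}
Let $f$ and $g$ be holomorphic or Maass Hecke cusp forms for $\mathrm{SL}_2(\Z)$. Then, for every integer $q\geqslant 1$,
\[
\sumstar_{\chi\Mod q}\big|L\big(\tfrac12,f\times g\otimes\chi\big)\big|^2\ll_{f,g,\eps}q^{2-\delta+\eps},
\]
and, for every $T\geqslant 1$,
\[
\sumstar_{\chi\Mod q}\int_{-T}^T\big|L\big(\tfrac12+it,f\times g\otimes\chi\big)\big|^2\dx t\ll_{f,g,\eps}(qT)^{2-\delta+\eps}.
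\]
\end{thm}

Under the Ramanujan--Selberg conjecture the proof gives the exponent $\frac53$, the same as in \eqref{eighth}. For $f\neq g$, we know of no earlier power saving in the $q$-aspect valid for every modulus, or for every prime. Pointwise subconvexity for these $L$-functions is known by work of Michel and Venkatesh~\cite{MV}, and Blomer, Jana and Nelson~\cite{BJN} reached the Weyl exponent in the $t$-aspect. Such bounds do not by themselves improve \eqref{largesieve}: even a Weyl bound for each twist would only give $q^{7/3+\eps}$.

Theorem~\ref{main} follows from a statement about additive twists that holds much more generally. Call $(f,g)$ an \emph{admissible pair of level $M$} if $f$ and $g$ are cusp forms for $\Gamma_1(M)$ and one of the following holds:
\begin{itemize}
\item each of $f$, $g$ is holomorphic of integral weight or a Maass form of weight zero;
\item $4\mid M$, and both are holomorphic of half-integral weight at least $\frac52$.
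\end{itemize}
Let $\lambda_f(n)$ and $\lambda_g(n)$ be their Fourier coefficients, normalized to be bounded in mean square. The Rankin--Selberg series
\[
D(s,a/q):=\sum_{n\geqslant 1}\frac{\lambda_f(n)\overline{\lambda_g(n)}\,e(an/q)}{n^s}
\]
continues to $\Real s>\frac12$ with at most a simple pole at $s=1$.

\begin{thm}
\label{additive}
Let $(f,g)$ be an admissible pair of level $M$, and let $\frac12<\sigma\leqslant\frac34$. Then, for every $q$ coprime to $M$ and every $T\geqslant1$,
\[
\sumstar_{a\Mod q}\int_{-T}^T|D(\sigma+it,a/q)|^2\dx t\ll_{f,g,\sigma,\eps}(qT)^{2-\delta+\eps}.
\]
\end{thm}

In arithmetic terms, the large sieve controls the variance of $\lambda_f(n)\overline{\lambda_g(n)}$, for $n$ of size $N$, in progressions to moduli up to $N^{1/2}$. Theorem~\ref{additive} passes this point for each individual modulus.

\begin{cor}
\label{progressions}
Let $(f,g)$ be an admissible pair of level $M$, and let $w\in C_c^\infty(0,\infty)$. For $(q,M)=1$ there are numbers $\mathfrak S(b,q)$, independent of $w$ and $N$, such that for all $N\geqslant1$
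\[
\sum_{b\Mod q}\bigg|\sum_{n\equiv b\Mod q}\lambda_f(n)\overline{\lambda_g(n)}\,w\Big(\frac nN\Big)-\mathfrak S(b,q)\frac Nq\int_0^\infty w(y)\dx y\bigg|^2\ll_{f,g,w,\eps}N^{1+\eps}q^{1-\delta+\eps}.
\]
\end{cor}

Thus, for $q\leqslant N^{96/167-\eps}$, where $\frac{96}{167}=0.574\ldots$, the error is smaller than $N/q$ by a power of $N$ in almost all residue classes. By the Cauchy--Schwarz inequality, the correlation of $\lambda_f(n)\overline{\lambda_g(n)}$ with \emph{any} bounded function of period $q$ is evaluated with error $O(N^{1/2+\eps}q^{1-\delta/2+\eps})$. If $f=g$ is a Hecke eigenform in Kohnen's plus space of level $4$, then $|\lambda_f(|d|)|^2$ is proportional to the central value of the $d$th quadratic twist of its Shimura lift, for fundamental discriminants $d$ of the appropriate sign~\cite{KZ}. In that case the results concern a Dirichlet series built from central $L$-values, for which no Euler product is available.

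We stress what is not proved here. The exponent $2-\delta$ is far from the conjectured $1$, and our method does not give the twelfth moment bound $q^{2+\eps}$ for prime $q$, which as far as we know remains open.

Several ingredients are borrowed. Bounding a period by the amplified norm of a product of two forms, and regrouping the resulting four factors, is the method of Venkatesh~\cite{Venkatesh} and Michel--Venkatesh~\cite{MV} for a single triple product $L$-value; see also Bernstein--Reznikov~\cite{BR}. Lemma~\ref{correlation} below is an instance of it, and is a soft form of the spectral reciprocity of Blomer--Khan~\cite{BK} and Zacharias~\cite{Zacharias}. Amplifying a whole thin family through a feature common to its Hecke eigenvalues goes back to work on forms of weight one by Duke~\cite{Duke} and Michel--Venkatesh~\cite{MV02}. What we add is the use of such an amplifier on the entire continuous spectrum, together with a way around its zeros (Lemma~\ref{hardy}).

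\smallskip
\textbf{Overview:}
We sketch the argument for two Maass forms and $T=1$, suppressing $q^\eps$ factors and main terms. The bounded function
\[
\Psi(z)=f(z)\overline{g(z+1/q)}
\]
lives on a congruence surface of area about $q^2$. The surface has about $q$ cusps, and the constant terms of $\Psi$ at these cusps have the series $D(s,a/q)$ as Mellin transforms. If $\Psi_{\mathrm{Eis}}$ is the projection of $\Psi$ to the continuous spectrum, and norms refer to the probability measure, then
\begin{equation}
\label{rough1}
\sumstar_{a\Mod q}\big|D\big(\tfrac12,a/q\big)\big|^2\preccurlyeq q^2\|\Psi_{\mathrm{Eis}}\|^2.
\end{equation}
The trivial bound $\|\Psi_{\mathrm{Eis}}\|\ll1$ recovers \eqref{largesieve}. We must therefore show that $\Psi$ is almost entirely cuspidal.

The usual amplifier is tailored to one character $\chi$, and it cannot serve $q$ characters simultaneously. However, at the square of a prime $\ell$, the Eisenstein series attached to $\chi$ has the Hecke eigenvalue
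\[
\chi(\ell)^2\ell^{2it}+1+\overline\chi(\ell)^2\ell^{-2it},
\]
whose middle term does not depend on $\chi$ or $t$. On a typical cusp form, the corresponding eigenvalue has mean zero over $\ell$. So the average $\cA$ of these Hecke operators over $\ell\asymp P$ behaves like the identity on $\Psi_{\mathrm{Eis}}$, while it should be small on $\Psi$.

To confirm the latter, we expand $\|\cA\Psi\|^2$ into integrals of four cusp forms and pair $f$ with $f$ and $g$ with $g$. The two pairs are separated by the translation by $1/q$, so they are nearly independent by the spectral gap at $q$. This gives Proposition~\ref{amplified norm}, roughly
\begin{equation}
\label{rough2}
\|\cA\Psi\|^2\preccurlyeq P^{-1}+P^2q^{-1+2\theta},
\end{equation}
and we choose $P=q^\delta$. The eigenvalue of $\cA$ may vanish for some $\chi$ and $t$. It is analytic in $t$, however, and Harnack's inequality shows that its zeros cost nothing slightly to the right of the critical line. The outcome is Proposition~\ref{constant term bound}. In section~\ref{proof-sec} we combine it with a precise form of \eqref{rough1}.

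\smallskip
\textbf{Notation:}
The letter $\eps$ denotes an arbitrarily small positive number, not always the same. From now on, implied constants may depend on $\eps$, $\sigma$, $M$, the forms $f$ and $g$, and the fixed test vectors and weights that we choose. They never depend on $q$, $T$, or the parameters $u$ and $r$ below. The symbol $\preccurlyeq$, used only in the overview, means $\ll$ up to a factor $q^\eps$. A star restricts a sum to primitive characters or to reduced residue classes, and $e(z)=e^{2\pi iz}$.

\section{Preliminaries}

\subsection{Cusp forms on the adelic group}
Let $G=\mathrm{SL}_2$ and $X=G(\Q)\backslash G(\A)$. Put
\[
K_r=\prod_{p\mid r}G(\Z_p),\qquad K_{\mathrm{fin}}=\prod_pG(\Z_p),\qquad K=\mathrm{SO}(2)\times K_{\mathrm{fin}}.
\]
The space $X$ and all compact groups carry their invariant probability measures. We write $\mu(F)=\int_XF$ and $R(h)F(x)=F(xh)$, and we set
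\[
\bn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\bnb(v)=\begin{pmatrix}1&0\\v&1\end{pmatrix},\qquad
\ba(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\]
Here $x\in\A$, and real arguments are always placed at the archimedean place.

Fix an admissible pair $(f,g)$ of nonzero forms. In the case of integral weight, $f$ lifts to a function $\varphi_f$ on $X$. In the case of half-integral weight, it lifts to the metaplectic double cover of $G(\A)$; see~\cite{Gelbart}. We need only the following facts about this cover.
\begin{itemize}
\item The groups $G(\Q)$, $\bn(\A)$, $G(\Z_p)$ for $p\nmid M$, and the upper and lower triangular subgroups of $G(\R)$ with positive diagonal lift canonically.
\item Lifts of elements supported at disjoint sets of places commute.
\item Changing a lift only changes the sign of a form. Hence the product of one form with the conjugate of another is a function on $X$.
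\end{itemize}
We do not distinguish elements from their lifts, and we treat both cases together.

Let $\psi$ be the character of $\Q\backslash\A$ which is trivial on $\prod_p\Z_p$ and equals $e(\,\cdot\,)$ on $\R$. The Fourier expansion of $f$ reads
\begin{equation}
\label{fourier}
\varphi_f(\bn(x)\ba(y))=\sum_{n\neq0}\frac{\lambda_f(n)}{|n|^{1/2}}W_f(ny)\psi(nx),
\end{equation}
where the Whittaker function $W_f$ is real-analytic and not identically zero on $(0,\infty)$.

Let $V_f$ be the space of smooth vectors in the closed span of the archimedean translates of $\varphi_f$, and define $V_g$ likewise. These spaces are stable under the Lie algebra of $G(\R)$. Each of their elements $\varphi$ is bounded and satisfies
\begin{equation}
\label{decay}
\varphi(\bn(x)\ba(y)k)\ll_A y^{-A}\qquad(x\in\A,\ y\geqslant1,\ k\in K)
\end{equation}
for every $A>0$. Moreover, $\varphi$ is fixed by $G(\Z_p)$ for all $p\nmid M$, and by an open subgroup $K'\subseteq K_M$ depending only on $M$.

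\subsection{Hecke operators and the spectral gap}
Let $\bt_r\in G(\A)$ equal $\diag(r,r^{-1})$ at the primes dividing $r$ and the identity elsewhere, and put
\[
\cT_r:=\int_{K_r}R(k\bt_r)\dx k.
\]
On $K_r$-invariant functions, $\cT_r$ is the Hecke operator of the double coset $K_r\bt_rK_r$ divided by its degree $r^2\prod_{p\mid r}(1+p^{-1})$. The next lemma records the known bounds that we use.

\begin{lem}
\label{gap}
\textup{(1)} Let $\varphi$ lie in $V_f$ or $V_g$, let $(r,M)=1$, and let $h\in K_r\bt_rK_r$. Then
\[
\langle R(h)\varphi,\varphi\rangle\ll r^{-1+2\theta+\eps}\|\varphi\|^2.
\]
\textup{(2)} Let $F_1,F_2$ be smooth $K_q$-invariant functions on $X$, let $h\in K_q\bt_qK_q$, and let $u\in\R$. Then
\[
\langle F_1,R(\bn(u)h)F_2\rangle=\mu(F_1)\overline{\mu(F_2)}+O\Big(\big(q(1+|u|)\big)^{-1+2\theta+\eps}\mathcal S(F_1)\mathcal S(F_2)\Big),
\]
where $\mathcal S$ is an $L^2$-Sobolev norm of fixed order involving only archimedean derivatives.
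\end{lem}

\begin{proof}
By invariance, we may replace $R(h)$ by $\pm\cT_r$ in (1) and by $\cT_q$ in (2). The orthogonal complement of the constants in $L^2(X)$ is made up of unitary Eisenstein series and restrictions of cusp forms on $\mathrm{GL}_2$. By \cite{KS}, the operator $\cT_r$ therefore has norm $O(r^{-1+2\theta+\eps})$ on the $K_r$-invariant part of this complement. For holomorphic forms of half-integral weight at least $\frac52$, the Shimura lift is cuspidal~\cite{Shimura}, so Deligne's theorem~\cite{Deligne} gives the same bound with $\theta=0$. This proves (1).

For (2), note that $\cT_q$ commutes with archimedean derivatives, so that
\[
\mathcal S\big(\cT_q(F_2-\mu(F_2))\big)\ll q^{-1+2\theta+\eps}\mathcal S(F_2).
\]
The bound of \cite{KS} at the archimedean place and the resulting decay of matrix coefficients (see \cite[\S9.1]{Venkatesh} or \cite[\S2.5]{MV}) supply the further factor $(1+|u|)^{-1+2\theta+\eps}$.
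\end{proof}

It will be important that (2) is uniform in the level of $F_1$ and $F_2$ at primes not dividing $q$.

\subsection{Constant terms}
Let $F$ be a bounded smooth function on $X$. Define
\[
F^\circ(h):=\int_{\Q\backslash\A}F(\bn(x)h)\dx x,\qquad c_F(y,k):=y^{-1/2}\big(F^\circ(\ba(y)k)-\mu(F)\big),
\]
and let $\mathcal H$ be the space $L^2((0,\infty)\times K)$ for the measure $y^{-1}\dx y\dx k$. The following is Bessel's inequality for the continuous spectrum.

\begin{lem}
\label{bessel}
We have $\|c_F\|_{\mathcal H}\ll\|F\|$, with an absolute implied constant.
\end{lem}

\begin{proof}
Let $B$ be the upper triangular subgroup of $G$. Let $\phi$ be smooth and compactly supported on $\bn(\A)B(\Q)\backslash G(\A)$, and put $E_\phi(h)=\sum_{\gamma\in B(\Q)\backslash G(\Q)}\phi(\gamma h)$. In the coordinates $\ba(y)k$, the quotient measure on $\bn(\A)B(\Q)\backslash G(\A)$ is a constant multiple of $y^{-2}\dx y\dx k$. Unfolding gives
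\[
\langle F^\circ-\mu(F),\phi\rangle=\langle F,E_\phi-\mu(E_\phi)\rangle.
\]
The residual spectrum of $X$ consists of the constants, and the intertwining operator is unitary on the critical line. The inner product formula for incomplete Eisenstein series (see \cite[\S4]{GJ}, or \cite[Chapters 7 and 11]{Iwaniec} in classical language) therefore gives $\|E_\phi-\mu(E_\phi)\|^2\leqslant2\|\phi\|^2$. The lemma follows by duality.
\end{proof}

Hecke operators act on constant terms by dilations. For a prime $\ell$, let $\bd_\ell\in K_{\mathrm{fin}}$ equal $\diag(\ell,\ell^{-1})$ at every prime $p\neq\ell$ and the identity at $\ell$.

\begin{lem}
\label{hecke}
If $F$ is $K_\ell$-invariant, then
\[
c_{(\ell+1)\cT_\ell F}(y,k)=c_F(\ell^{-2}y,\bd_\ell^{-1}k)+(1-\ell^{-1})c_F(y,k)+c_F(\ell^2y,\bd_\ell k).
\]
\end{lem}

\begin{proof}
We may assume that $\mu(F)=0$ and that $k$ is trivial at $\ell$. Inside $G(\Q_\ell)$,
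\[
K_\ell\bt_\ell K_\ell=\bigsqcup_{j\Mod{\ell^2}}\bn(j)\bt_\ell K_\ell\ \sqcup\bigsqcup_{0<j<\ell}\bn(j/\ell)K_\ell\ \sqcup\ \bt_\ell^{-1}K_\ell.
\]
These representatives commute with $h=\ba(y)k$, so
\[
(\ell^2+\ell)(\cT_\ell F)^\circ(h)=\ell^2F^\circ(\bt_\ell h)+(\ell-1)F^\circ(h)+F^\circ(\bt_\ell^{-1}h).
\]
Since $F^\circ$ is left invariant under $\diag(\ell,\ell^{-1})\in G(\Q)$, we have $F^\circ(\bt_\ell^{\pm1}h)=F^\circ(\ba(\ell^{\mp2}y)\bd_\ell^{\mp1}k)$. Dividing by $\ell y^{1/2}$ gives the claim.
\end{proof}

\subsection{Dividing by the amplifier}
After a Mellin transform, the dilations in Lemma~\ref{hecke} become multiplication by a Dirichlet polynomial, which may vanish on the critical line. The next lemma lets us divide by it regardless.

\begin{lem}
\label{hardy}
Let $P$ be sufficiently large, let $\cP$ be a nonempty set of primes in $[P,2P]$, and let $|\omega_\ell|=1$ for $\ell\in\cP$. Put
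\begin{equation}
\label{multiplier}
m(z):=\frac1{|\cP|}\sum_{\ell\in\cP}\big(\overline{\omega_\ell}\,\ell^{2z}+1-\ell^{-1}+\omega_\ell\,\ell^{-2z}\big).
\end{equation}
Suppose that $c\in L^2((0,\infty),y^{-1}\dx y)$ vanishes for $y>Y$, and let $\widehat c(z)=\int_0^\infty c(y)y^{z-1}\dx y$. Then, for every $\eta\geqslant1/\log P$,
\[
\int_0^\infty|c(y)|^2\Big(\frac yY\Big)^{2\eta}\frac{\dx y}y\ll\int_\R|m(it)\widehat c(it)|^2\dx t,
\]
with an absolute implied constant.
\end{lem}

\begin{proof}
The left-hand side decreases with $\eta$, so we take $\eta=1/\log P$. On the half-plane $\Real z>0$, the function $C(z)=Y^{-z}\widehat c(z)$ lies in the Hardy space $H^2$, and $m_0(z)=\frac13(2P)^{-2z}m(z)$ satisfies $|m_0|\leqslant1$. Let $\Pi_z(t)=\pi^{-1}(\Real z)|z-it|^{-2}$ be the Poisson kernel, and put
\[
U(z):=-\int_\R\Pi_z(t)\log|m_0(it)|\dx t.
\]
Then $U$ is harmonic, and $0\leqslant U(z)\leqslant-\log|m_0(z)|$ by subharmonicity.

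Let $\Real z=\eta$ and $z'=z+\frac12\pi i\eta$. For $\ell\in\cP$ we have $|\ell^{2z}|\asymp1$ and $\ell^{\pm2z'}=-\ell^{\pm2z}+O(\eta)$. Hence
\[
m(z)+m(z')=2+O(\eta).
\]
It follows that $|m_0|\gg1$, and so $U\ll1$, at one of the points $z$, $z'$. Their hyperbolic distance in the half-plane is an absolute constant. By Harnack's inequality, $U(z)\ll1$ on the whole line $\Real z=\eta$.

Since $C\in H^2$,
\[
\log|C(z)|\leqslant\int_\R\Pi_z(t)\log|C(it)|\dx t=\int_\R\Pi_z(t)\log|C(it)m_0(it)|\dx t+U(z).
\]
Jensen's inequality now gives $|C(z)|^2\ll\int_\R\Pi_z(t)|m(it)\widehat c(it)|^2\dx t$ for $\Real z=\eta$. We integrate along this line and apply Plancherel's theorem.
\end{proof}

\section{The amplified norm}
From now on $(q,M)=1$. For $u\in\R$ and $a$ coprime to $q$, let $x_{u,a}\in G(\A)$ equal $\bn(u)$ at infinity, $\bn(a/q)$ at the primes dividing $q$, and the identity elsewhere. Given $\varphi_1\in V_f$ and $\varphi_2\in V_g$, our central object is the function
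\[
\Psi_{u,a}=\Psi_{u,a}[\varphi_1,\varphi_2]:=\varphi_1\cdot\overline{R(x_{u,a})\varphi_2}
\]
on $X$. It depends only on $a$ modulo $q$, is bounded uniformly in $u$, $a$ and $q$, and is $K_r$-invariant whenever $(r,qM)=1$. In this section and the next we abbreviate
\[
\Psi:=\Psi_{u,1},\qquad Q:=q(1+|u|).
\]

\subsection{Correlations of Hecke translates}
For a general function of mean zero, the correlation with a translate by $\bt_r$ can be as large as $r^{-1}$. The product structure of $\Psi$ essentially squares this saving, up to an error that is small in terms of $Q$.

\begin{lem}
\label{correlation}
Let $(r,qM)=1$ and $h\in K_r\bt_rK_r$. Then
\[
\langle R(h)\Psi,\Psi\rangle\ll r^{-2+4\theta+\eps}+Q^{-1+2\theta+\eps}.
\]
\end{lem}

\begin{proof}
Put $F_j=R(h)\varphi_j\cdot\overline{\varphi_j}$ for $j=1,2$. The elements $h$ and $x_{u,1}$ are supported at disjoint sets of places, so they commute. Regrouping the four factors gives
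\[
\langle R(h)\Psi,\Psi\rangle=\langle F_1,R(x_{u,1})F_2\rangle.
\]
Each $F_j$ is a $K_q$-invariant function on $X$. Translation by $h$ preserves sup-norms and commutes with archimedean derivatives, so $\mathcal S(F_j)\ll1$ uniformly in $r$. The finite part of $x_{u,1}$ lies in $K_q\bt_qK_q$. By Lemma~\ref{gap}(2), the inner product is therefore $\mu(F_1)\overline{\mu(F_2)}+O(Q^{-1+2\theta+\eps})$. Finally, $\mu(F_j)\ll r^{-1+2\theta+\eps}$ by Lemma~\ref{gap}(1).
\end{proof}

\subsection{Executing the amplification}
Suppose that $Q$ is sufficiently large. Put $P=Q^\delta$, and let $\cP$ be the set of primes in $[P,2P]$ not dividing $qM$, so that $|\cP|\gg P/\log P$. Our amplifier is
\[
\cA:=\frac1{|\cP|}\sum_{\ell\in\cP}(\ell+1)\cT_\ell.
\]

\begin{prop}
\label{amplified norm}
We have $\|\cA\Psi\|^2\ll Q^{-\delta+\eps}$.
\end{prop}

\begin{proof}
For distinct $\ell,\ell'\in\cP$, the inner product $\langle\cT_\ell\Psi,\cT_{\ell'}\Psi\rangle$ is an average of $\langle R(h)\Psi,\Psi\rangle$ over elements $h\in K_r\bt_rK_r$ with $r=\ell\ell'$. By Lemma~\ref{correlation},
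\[
\langle\cT_\ell\Psi,\cT_{\ell'}\Psi\rangle\ll Q^\eps\big(P^{-4+8\theta}+Q^{-1+2\theta}\big).
\]
On the diagonal,
\[
\|\cT_\ell\Psi\|^2=\int_{K_\ell}\langle R(\bt_\ell^{-1}k\bt_\ell)\Psi,\Psi\rangle\dx k.
\]
Let $\nu$ be the $\ell$-adic valuation of the upper right entry of $k$. The set where $\nu\geqslant2$ has measure $O(\ell^{-2})$, and there we bound the integrand by $O(1)$. For $\nu\in\{0,1\}$, the corresponding set has measure $O(\ell^{-\nu})$, and Lemma~\ref{correlation} applies with $r=\ell^{2-\nu}$. Thus
\[
\|\cT_\ell\Psi\|^2\ll Q^\eps\big(P^{-2}+P^{-3+4\theta}+P^{-4+8\theta}+Q^{-1+2\theta}\big).
\]
Summing over $\ell$ and $\ell'$, and using $8\theta<1$, we obtain
\[
\|\cA\Psi\|^2\ll Q^\eps\big(P^{-1}+P^2Q^{-1+2\theta}\big).
\]
Both terms in parentheses equal $Q^{-\delta}$.
\end{proof}

\section{Constant term estimates}
We now convert Proposition~\ref{amplified norm} into a bound for the constant terms of $\Psi$ itself. Fix $\frac12<\sigma\leqslant\frac34$, and define
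\[
\cN(F):=\int_0^\infty\big|F^\circ(\ba(y))-\mu(F)\big|^2y^{2\sigma-2}\frac{\dx y}y.
\]

\begin{prop}
\label{constant term bound}
For fixed $\varphi_1\in V_f$ and $\varphi_2\in V_g$, and for all $q$ coprime to $M$ and all $u\in\R$,
\[
\int_K\cN(R(k)\Psi)\dx k\ll Q^{-\delta+\eps}.
\]
\end{prop}

\begin{proof}
Put $\eta=\sigma-\frac12$, so that the left-hand side is $\|y^\eta c_\Psi\|_{\mathcal H}^2$. This is $O(1)$, by Lemma~\ref{bessel} for $y\leqslant1$ and by the boundedness of $\Psi$ for $y>1$. We may therefore assume that $Q$ is large, and in particular that $\eta\geqslant1/\log P$.

Let $Y=Q^\eps$, and write $c_\Psi=c_0+c_1$, with $c_0$ supported on $y\leqslant Y$ and $c_1$ on $y>Y$. By \eqref{decay} for $\varphi_1$ and the boundedness of $\varphi_2$, we have $\Psi^\circ(\ba(y)k)\ll Q^{-1}$ for $y>Y$. Also $|\mu(\Psi)|\leqslant|\mu(\cA\Psi)|\leqslant\|\cA\Psi\|$. Since $\eta\leqslant\frac14$, this gives
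\begin{equation}
\label{tail}
\|c_1\|_{\mathcal H}\leqslant\|y^\eta c_1\|_{\mathcal H}\ll\|\cA\Psi\|+Q^{-1}.
\end{equation}

Define an operator $\mathcal B$ on $\mathcal H$ by
\[
\mathcal Bc(y,k):=\frac1{|\cP|}\sum_{\ell\in\cP}\Big(c(\ell^{-2}y,\bd_\ell^{-1}k)+(1-\ell^{-1})c(y,k)+c(\ell^2y,\bd_\ell k)\Big).
\]
It has norm at most $3$, and $\mathcal Bc_\Psi=c_{\cA\Psi}$ by Lemma~\ref{hecke}. From Lemma~\ref{bessel} and \eqref{tail},
\begin{equation}
\label{Bbound}
\|\mathcal Bc_0\|_{\mathcal H}\ll\|\cA\Psi\|+Q^{-1}.
\end{equation}

The diagonal matrices $\bd$ in $K_{\mathrm{fin}}$ form a compact abelian group. Decompose $c_0$ orthogonally as $\sum_\omega c_{0,\omega}$, where $\omega$ runs over its characters and $c_{0,\omega}(y,\bd k)=\omega(\bd)c_{0,\omega}(y,k)$. The operator $\mathcal B$ respects this decomposition. It multiplies the Mellin transform of $c_{0,\omega}(\,\cdot\,,k)$ by the function \eqref{multiplier} with $\omega_\ell=\omega(\bd_\ell)$. We apply Lemma~\ref{hardy} for each $\omega$ and $k$, then sum over $\omega$ and integrate over $k$. By Plancherel's theorem, the result is
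\[
\|y^\eta c_0\|_{\mathcal H}\ll Y^\eta\|\mathcal Bc_0\|_{\mathcal H}.
\]
Combining this with \eqref{tail}, \eqref{Bbound} and Proposition~\ref{amplified norm} finishes the proof.
\end{proof}

\section{Proofs of the main results}
\label{proof-sec}
Proposition~\ref{constant term bound} concerns one function $\Psi_{u,1}$ averaged over $K$. We show that this average contains the averages over $a$ and $t$ in Theorem~\ref{additive}. We treat the finite places first and then the archimedean place.

\subsection{The average over residue classes}
For $a$ coprime to $q$, consider the matrices
\[
k=\begin{pmatrix}k_1&k_2\\qk_3&k_4\end{pmatrix}\in K_q,\qquad k_1,\dots,k_4\in\prod_{p\mid q}\Z_p,\qquad a(k_3+k_4)\equiv k_1\Mod q.
\]
The matrices with lower left entry divisible by $q$ form a subgroup of index $q\prod_{p\mid q}(1+p^{-1})$ in $K_q$. On it, $k_1$ is a unit, $k_4\equiv k_1^{-1}\Mod q$, and $k_3$ is uniformly distributed and independent of $k_1$. The congruence fixes $k_3$ modulo $q$ in terms of $k_1$. Our matrices therefore form a set of measure $\gg q^{-2-\eps}$, and these sets are disjoint for distinct $a$ modulo $q$. For such a matrix, $k_3+k_4$ is a unit, and at the primes dividing $q$
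\[
k\,\bn\Big(\frac1q\Big)=\bn\Big(\frac{k_1}{q(k_3+k_4)}\Big)\begin{pmatrix}k_1k_4/(k_3+k_4)&k_2\\qk_3&k_3+k_4\end{pmatrix}\in\bn\Big(\frac aq\Big)K_q.
\]
Consequently $R(k)\Psi_{u,1}=\pm\Psi_{u,a}$. Both functions are fixed by $K'$ and by $G(\Z_p)$ for $p\nmid qM$. Proposition~\ref{constant term bound} thus gives
\[
\sumstar_{a\Mod q}\int_{\mathrm{SO}(2)}\cN(R(k)\Psi_{u,a})\dx k\ll q^{2}\big(q(1+|u|)\big)^{-\delta+\eps}.
\]
The Iwasawa decomposition of $\bnb(v)$ has the form $\bn(x)\ba((1+v^2)^{-1})k_v$, where $k_v$ is the rotation by $\arctan v$. Hence $\cN(R(\bnb(v))F)\asymp\cN(R(k_v)F)$ for $0\leqslant v\leqslant1$, and we conclude that
\begin{equation}
\label{finite average}
\sumstar_{a\Mod q}\int_0^1\cN\big(R(\bnb(v))\Psi_{u,a}\big)\dx v\ll q^{2}\big(q(1+|u|)\big)^{-\delta+\eps}.
\end{equation}

\subsection{The archimedean average}
Next we trade the average over $v$ for one over $u$. Let $T\geqslant1$, $|u|\leqslant T$ and $0\leqslant v\leqslant1/(2T)$. Put $u_v=u/(1-uv)$, so that $|u_v|\leqslant2T$. Direct computation gives
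\[
\bnb(v)\bn(u_v)=\bn(u)\mathbf p_v,\qquad
\mathbf p_v=\begin{pmatrix}1-uv&0\\v&(1-uv)^{-1}\end{pmatrix},\qquad
\mathbf p_v^{-1}\frac{\partial\mathbf p_v}{\partial v}=\mathsf N-u_v\mathsf H,
\]
where $\mathsf N=\big(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\big)$ and $\mathsf H=\big(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\big)$. By continuity in $v$, the first identity also holds in the double cover. Define
\[
\Phi_v[\varphi_1,\varphi_2]:=R(\bnb(v))\Psi_{u_v,a}[\varphi_1,\varphi_2]=\Psi_{u,a}\big[R(\bnb(v))\varphi_1,R(\mathbf p_v)\varphi_2\big].
\]
Then $\Phi_0=\Psi_{u,a}$, and the second expression shows that
\[
\frac{\partial}{\partial v}\Phi_v[\varphi_1,\varphi_2]=\Phi_v[\mathsf N\varphi_1,\varphi_2]+\Phi_v[\varphi_1,\mathsf N\varphi_2]-u_v\Phi_v[\varphi_1,\mathsf H\varphi_2].
\]
For each $y$, apply the elementary inequality
\[
|\phi(0)|^2\ll T\int_0^{1/(2T)}\big(|\phi(v)|^2+T^{-2}|\phi'(v)|^2\big)\dx v
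\]
to $\phi(v)=\Phi_v^\circ(\ba(y))-\mu(\Phi_v)$. Integrating over $y$, we find
\[
\cN(\Psi_{u,a})\ll T\sum_{(\varphi_1',\varphi_2')}\int_0^{1/(2T)}\cN\big(R(\bnb(v))\Psi_{u_v,a}[\varphi_1',\varphi_2']\big)\dx v.
\]
The sum is over the four fixed pairs $(\varphi_1,\varphi_2)$, $(\mathsf N\varphi_1,\varphi_2)$, $(\varphi_1,\mathsf N\varphi_2)$ and $(\varphi_1,\mathsf H\varphi_2)$ in $V_f\times V_g$. We sum over $a$ and integrate over $u$. For fixed $v$, the substitution $u\mapsto u_v$ has derivative $(1-uv)^{-2}\asymp1$. Applying \eqref{finite average} to each pair yields
\begin{equation}
\label{full average}
\sumstar_{a\Mod q}\int_{-T}^T\cN(\Psi_{u,a})\dx u\ll q^2T\int_{-2T}^{2T}\big(q(1+|u|)\big)^{-\delta+\eps}\dx u\ll(qT)^{2-\delta+\eps}.
\end{equation}

\subsection{Proof of Theorem~\ref{additive}}
Choose $\beta\in C_c^\infty(0,\infty)$ such that $W:=\beta W_f\overline{W_g}$ is not identically zero, and let $\widehat\beta(x)=\int_\R\beta(y)e(-xy)\dx y$. We take
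\[
\varphi_1=\int_\R\widehat\beta(x)R(\bn(x))\varphi_f\dx x,\qquad\varphi_2=\varphi_g.
\]
Since $\widehat\beta$ is a Schwartz function, $\varphi_1\in V_f$. Its expansion is \eqref{fourier} with $W_f$ replaced by $\beta W_f$. Therefore
\[
\Psi_{u,a}^\circ(\ba(y))=\sum_{n\geqslant1}\frac{\lambda_f(n)\overline{\lambda_g(n)}}n\,e\Big(\frac{an}q\Big)W(ny)e(-nuy),
\]
which vanishes for large $y$. Put $Z_u(s)=\int_0^\infty W(y)e(-uy)y^{s-2}\dx y$ and $\mu=\mu(\Psi_{u,a})$. For $\Real s>1$,
\begin{equation}
\label{mellin}
D(s,a/q)Z_u(s)=\int_0^1\big(\Psi_{u,a}^\circ(\ba(y))-\mu\big)y^{s-2}\dx y+\int_1^\infty\Psi_{u,a}^\circ(\ba(y))y^{s-2}\dx y+\frac\mu{s-1}.
\end{equation}
The bound \eqref{full average} holds with $\sigma$ arbitrarily close to $\frac12$. So, for almost every $u$, the first integral converges absolutely for $\Real s>\frac12$, and \eqref{mellin} persists there. For $\frac12<\Real s<1$, its right-hand side equals $\int_0^\infty(\Psi_{u,a}^\circ(\ba(y))-\mu)y^{s-2}\dx y$. Plancherel's theorem gives
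\begin{equation}
\label{plancherel}
\cN(\Psi_{u,a})=\frac1{2\pi}\int_\R|D(\sigma+it,a/q)|^2|Z_u(\sigma+it)|^2\dx t.
\end{equation}

As a function of $u$, $Z_u(s)$ is the Fourier transform of $W(y)y^{s-2}$. Uniformly for $\frac12\leqslant\Real s\leqslant2$, we thus have
\[
\int_\R|Z_u(s)|^2\dx u\gg1,\qquad\int_\R u^2|Z_u(s)|^2\dx u\ll|s|^2.
\]
Hence there is a constant $C\geqslant1$ such that
\begin{equation}
\label{lower}
\int_{-CT}^{CT}|Z_u(s)|^2\dx u\gg1\qquad\big(\tfrac12\leqslant\Real s\leqslant2,\ |\operatorname{Im}s|\leqslant T\big).
\end{equation}
Insert \eqref{plancherel} into \eqref{full average} with $CT$ in place of $T$, and discard the range $|t|>T$. By \eqref{lower}, this proves Theorem~\ref{additive}.\qed

\subsection{Proof of Theorem~\ref{main}}
Here $M=1$, and we normalize $\lambda_f(n)$ and $\lambda_g(n)$ to be the Hecke eigenvalues, which are real. For primitive $\chi$ with Gauss sum $\tau(\chi)$,
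\[
L(s,f\times g\otimes\chi)=\frac{L(2s,\chi^2)}{\tau(\overline\chi)}\sumstar_{a\Mod q}\overline\chi(a)D(s,a/q).
\]
On the line $\Real s=\frac12+\eps$ we have $L(2s,\chi^2)\ll1$. Since $|\tau(\overline\chi)|^2=q$, orthogonality of characters shows that on this line
\begin{equation}
\label{gauss}
\sumstar_{\chi\Mod q}|L(s,f\times g\otimes\chi)|^2\ll\sumstar_{a\Mod q}|D(s,a/q)|^2.
\end{equation}

To return to the critical line, put
\[
I(\alpha):=\sumstar_{\chi\Mod q}\int_{\Real s=\alpha}\big|L(s,f\times g\otimes\chi)e^{(s/T)^2}\big|^2\,|\mathrm ds|\qquad\big(0\leqslant\alpha\leqslant\tfrac34\big).
\]
The $L$-functions are holomorphic in this strip, and they are bounded polynomially in $q$ and $|s|$ by the convexity bound~\cite[Chapter 5]{IK}. So $I(0)\ll(qT)^{O(1)}$, and $\log I$ is convex by the three lines theorem for mean squares. By \eqref{gauss} and Theorem~\ref{additive}, applied at the heights $2^jT$ for $j\geqslant0$, we have $I(\frac12+\eps)\ll(qT)^{2-\delta+\eps}$. Therefore
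\[
I(\alpha)\ll(qT)^{2-\delta+O(\eps)}\qquad\big(|\alpha-\tfrac12|\leqslant\eps\big).
\]
The case $\alpha=\frac12$ is the second assertion of Theorem~\ref{main}. For the first, take $T=1$ and bound each $|L(\frac12,f\times g\otimes\chi)|^2$ by its mean value over the disc $|s-\frac12|\leqslant\eps$.\qed

\subsection{Proof of Corollary~\ref{progressions}}
Take $\sigma=\frac12+\frac\eps2$ in the definition of $\cN$. In the region $\frac12+\eps\leqslant\Real s\leqslant2$, $|\operatorname{Im}s|\geqslant1$, the Cauchy--Schwarz inequality applied to \eqref{mellin} gives $|D(s,a/q)Z_u(s)|^2\ll1+\cN(\Psi_{u,a})$. Integrating over $u$ and using \eqref{full average} and \eqref{lower}, we see that $D(s,a/q)$ grows at most polynomially there.

Let $r\mid q$ and $(a,r)=1$. Let $\rho(a/r)$ be the residue of $D(s,a/r)$ at $s=1$, and let $\widetilde w$ be the Mellin transform of $w$. Mellin inversion and a shift of contour give
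\begin{align*}
E(a/r)&:=\sum_{n\geqslant1}\lambda_f(n)\overline{\lambda_g(n)}\,e\Big(\frac{an}r\Big)w\Big(\frac nN\Big)-\rho(a/r)\widetilde w(1)N\\
&\phantom{:}=\frac1{2\pi i}\int_{\Real s=1/2+\eps}D(s,a/r)\widetilde w(s)N^s\dx s.
\end{align*}
Since $\widetilde w$ decays rapidly, the Cauchy--Schwarz inequality and Theorem~\ref{additive} yield
\[
\sumstar_{a\Mod r}|E(a/r)|^2\ll N^{1+2\eps}r^{2-\delta+\eps}.
\]
Now define
\[
\mathfrak S(b,q):=\sum_{r\mid q}\ \sumstar_{a\Mod r}\rho(a/r)e(-ab/r).
\]
By Parseval's identity modulo $q$, the left-hand side of Corollary~\ref{progressions} equals
\[
\frac1q\sum_{r\mid q}\ \sumstar_{a\Mod r}|E(a/r)|^2\ll N^{1+2\eps}q^{1-\delta+\eps},
\]
as required.\qed

\end{document}
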